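\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{egs}[thm]{Examples}

\newcommand{\sC}{\mathscr C}\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}\newcommand{\sM}{\mathscr M}
\newcommand{\sS}{\mathscr S}\newcommand{\sT}{\mathscr T}
\newcommand{\cE}{\mathcal E}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\bV}{\mathbf V}
\newcommand{\bVt}{\widetilde{\mathbf V}}
\newcommand{\I}{\mathbb I}\newcommand{\T}{\mathbb T}
\newcommand{\f}{_{\mathbf f}}\newcommand{\fib}{\twoheadrightarrow}
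\newcommand{\Ty}{\mathrm{Ty}}\newcommand{\Tm}{\mathrm{Tm}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ElTop}{\mathrm{ElTop}}\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\El}{\mathsf{El}}\newcommand{\Path}{\mathsf{Path}}
\newcommand{\Ext}{\mathsf{Ext}}\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Tot}{\mathsf{Tot}}\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Ind}{\mathsf{Ind}}\newcommand{\good}{\mathsf{good}}
\newcommand{\refl}{\mathsf{refl}}\newcommand{\node}{\mathsf{node}}
\newcommand{\hfib}{\mathsf{fib}}
\newcommand{\ssum}[1]{{\textstyle\sum_{#1}}\,}
\newcommand{\sprod}[1]{{\textstyle\prod_{#1}}\,}

\begin{document}

\title[Univalence and higher inductive types]{Univalence and higher inductive types for elementary $\infty$-toposes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that homotopy type theory, with a cumulative hierarchy of univalent universes closed under natural numbers, W-types, pushouts and other higher inductive types, is the internal language of the elementary $\infty$-toposes that have the corresponding initial algebras.
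The eliminators compute judgmentally on point constructors, and the proof takes place in ZFC.
The internal language theorems known so far for univalent type theory include no inductive types and assume an unbounded supply of inaccessible cardinals.
Our method is to cut Shulman's gluing model down to a prescribed elementary $\infty$-topos.
As applications, we extend his theorem on oplax limits from inverse categories to arbitrary small $\infty$-categories, and we prove homotopy canonicity and the existence property in the presence of propositional resizing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A model of univalent type theory satisfies many equations on the nose, while the $\infty$-category it presents knows about them only up to homotopy.
This makes models hard to build.
\citet{S15} gave the first general way of making new ones from old: univalent universes are inherited by oplax limits over inverse categories, and in particular by gluing along a strong fibration functor.
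He obtained models in certain presheaf $\infty$-toposes and a $1$-truncated case of Voevodsky's homotopy canonicity conjecture.
He also suggested that his theorem should bear on the notion of elementary $\infty$-topos, which had not yet been defined.

Both applications have since been extended a long way.
All Grothendieck $\infty$-toposes have strict univalent universes \citep{S19}, although these are not shown there to be closed under pushouts, and \citet{Che22} used the Yoneda embedding to obtain models from elementary $\infty$-toposes.
Homotopy canonicity without truncation was announced by \citet{KSa} and proved by \citet{Boc}.

The strongest form that a closure theorem of this kind can take is the \emph{internal language conjecture} of \citet{KL}.
It says that models of type theory and suitably structured $\infty$-categories have the same homotopy theory, so that every construction on the latter can be performed on the former.
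For theories without universes, see \citet{KSz}, \citet{NU} and \citet{Che25}.
With univalent universes, two versions have just been proved, both building on \citet{AP}.
In that of \citet{Mar}, having enough universes is a property; in that of \citet{Pet}, a cumulative hierarchy is part of the structure.
Both are subject to two restrictions.
\begin{enumerate}[label=(\alph*)]
\item The only type formers are the unit type, dependent sums and products, identity types, and universes.
There are no natural numbers and no higher inductive types.
\item An unbounded supply of inaccessible cardinals is assumed.
\end{enumerate}

In this paper we remove both restrictions from the version with a cumulative hierarchy.
Let $\T$ be univalent type theory extended by any selection of the empty type, binary sums, natural numbers, W-types, pushouts, propositional truncations and propositional resizing.
More generally, it may contain any higher inductive types that are \emph{regular} in the sense of \S\ref{sec:hits}.
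The universes are strictly closed under these type formers, and the eliminators compute judgmentally on point constructors, as in the HoTT book \citep{Book}.
Theorem~\ref{thm:main} states, in ZFC, that localization is an equivalence of $\infty$-categories
\[ \Mod_\T[\mathcal W^{-1}] \;\simeq\; \ElTop_\T \]
between models of $\T$ and elementary $\infty$-toposes with the corresponding properties.

The proof rests on a lifting theorem.
If $N$ is a model and $P$ is a logical functor from an elementary $\infty$-topos $\cE$ to the localization of $N$, then $P$ is presented by a strict morphism of models $M\to N$.
We find $M$ inside the gluing of $N$ along $A\mapsto\Map(P-,A)$.
The closest earlier statement is Theorem~3.1 of \citet{Mar}, which also glues a given model to presheaves, under restrictions (a) and (b).
The passage from such a coherence result to an equivalence, by way of Cisinski's approximation theorem, follows \citet{NU} and \citet{Pet}.

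Three things are needed to make this work.
First, the gluing functor must be strict.
We obtain it from a strong fibration functor of global sections with values in Kan complexes, which \citet[\S13]{S15} asked for.
Our construction is a simplicial relative of Bocquet's strict Rezk completion.
Second, we need strict universes without large cardinals.
We place a classical model category inside a realizability model and enlarge a classical object classifier there, without changing its homotopy type.
This uses the internal method of \citet{OP} and a form of the Glue types of \citet{CCHM}.
(That univalence by itself needs no inaccessibles was pointed out by \citet{Rat}.)
Third, a homotopy-initial algebra must be made to compute.
We do this with a W-type of partial constructors, an idea adapted from the identity types of \citet{Swan}.

With the equivalence in hand, we return to Shulman's two theorems.
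Oplax limits of models can now be formed over any small $\infty$-category and along homotopy coherent diagrams, provided the necessary limits exist.
The resulting model is determined only up to equivalence.
Freyd's argument then gives homotopy canonicity and the disjunction and existence properties, with propositional resizing allowed.
This last application is the only place where we assume inaccessible cardinals.

We do not treat inductive-inductive definitions, such as the Cauchy reals of the HoTT book, nor Maruyama's setting in which morphisms need not preserve universes.

\subsection*{Organization}
In \S\ref{sec:models} we define the two sides of the equivalence for the basic theory, without inductive types.
The gluing functor is built in \S\ref{sec:global}, and the model in which it will take values in \S\S\ref{sec:host}--\ref{sec:tame}.
We prove the lifting theorem for the basic theory in \S\ref{sec:gluing}, and add higher inductive types in \S\ref{sec:hits}.
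The equivalence follows in \S\ref{sec:equiv}.
The applications are in \S\S\ref{sec:oplax}--\ref{sec:scones}.

\section{Models and elementary $\infty$-toposes}
\label{sec:models}

We use the \emph{type-theoretic fibration categories} of \citet[\S2]{S15}.
A \emph{strong fibration functor} between them preserves the terminal object, fibrations, acyclic cofibrations, and pullbacks of fibrations.
We write $x=y$ for identity types and $x\equiv y$ for strict equality.

\begin{defn}
A \textbf{model} of the basic theory $\T_0$ is a small contextual category with a unit type, dependent sums and dependent products (all with judgmental $\eta$) and intensional identity types, together with:
\begin{enumerate}
\item subpresheaves $\Ty_0\subseteq\Ty_1\subseteq\cdots$ exhausting the presheaf of types, each closed under these type formers (we say that members of $\Ty_n$ have \emph{level $n$});
\item closed types $U_n$ of level $n+1$, and natural bijections $\El:\Tm(\Theta,U_n)\cong\Ty_n(\Theta)$;
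\item for each $n$, closed terms witnessing function extensionality at level $n$ and univalence of $U_n$.
\end{enumerate}
Morphisms preserve all of this strictly.
\end{defn}

This notion is essentially algebraic, with sorts indexed by lists of levels.
Hence there is an initial model $\Syn_0$, and filtered colimits are computed on underlying sets.
We call a construction on types and terms \textbf{uniform} if it commutes strictly with substitution and does not depend on the level at which its inputs are regarded.
Every type former and term former of a model has to be uniform.

A map $p:\widetilde U\to U$ in an $\infty$-category $\cE$ with finite limits is \emph{univalent} if, for every $X$, pullback of $p$ defines a monomorphism of spaces $\Map(X,U)\to(\cE/X)^\simeq$.
The next definition is that of \citet[Definitions 3.1 and 3.4]{Pet}.

\begin{defn}
An \textbf{elementary $\infty$-topos} is a small, finitely complete, locally cartesian closed $\infty$-category with univalent maps $p_n:\widetilde U_n\to U_n$, whose pullbacks are called \emph{$n$-small}, such that:
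\begin{enumerate}
\item the $n$-small maps include the equivalences and are closed under composition, diagonals and dependent products;
\item $p_n$ and $U_n\to1$ are $(n+1)$-small;
\item every map is $n$-small for some $n$.
\end{enumerate}
A functor $F$ is \textbf{logical} if it preserves finite limits and dependent products and $Fp_n\simeq p_n$ for all $n$.
We obtain an $\infty$-category $\ElTop$.
\end{defn}

By univalence, an equivalence $Fp_n\simeq p_n$ is essentially unique if it exists.
We write $\gamma:\sC\to L\sC$ for the $\infty$-categorical localization of a type-theoretic fibration category at its homotopy equivalences.
We will use the following known facts.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1}
The localization of a category of fibrant objects has finite limits, and each of its maps is equivalent to the image of a fibration.
The localization functor preserves the terminal object and pullbacks of fibrations.
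Any functor that does so and inverts the weak equivalences induces a left exact functor on the localization \citep[\S7.5]{Cis}.
\item\label{L2}
A left exact functor $F$ between finitely complete $\infty$-categories is an equivalence if it induces one on homotopy categories.
It is also an equivalence if it is conservative and every map $X\to FY$ is equivalent over $FY$ to the image of a map into $Y$ \citep[\S7.6]{Cis}.
From the first statement, $F$ is fully faithful if it is so on homotopy categories.
\item\label{L3}
For a type-theoretic fibration category $\sC$, the homotopy category of $L\sC$ is $\sC$ modulo homotopy, and $L((\sC/A)\f)\simeq L\sC/A$.
Given function extensionality, $L\sC$ is locally cartesian closed, $\gamma$ preserves dependent products, and a fibration is univalent internally exactly when it is so in $L\sC$ \citep{Kap,Cis,GK,AP}.
\end{enumerate}
In particular, $L$ takes models to elementary $\infty$-toposes and morphisms to logical functors \citep{AP,Pet}.

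\begin{lem}\label{lem:eltop}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\ElTop$ has finite limits and filtered colimits, computed on underlying $\infty$-categories.
\item For a logical functor $F:\cE\to\cE'$ and $A\in\cE$, the space of logical extensions of $F$ along $\cE\to\cE/A$ is $\Map(1,FA)$.
\item A logical functor $F$ is an equivalence if $\pi_0\Map(1,A)\to\pi_0\Map(1,FA)$ is surjective for every $A$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The terminal $\infty$-category is an elementary $\infty$-topos.
In a pullback along logical functors, finite limits and dependent products are computed componentwise, and the three maps $p_n$ assemble to a map.
It classifies the componentwise $n$-small maps, because $\Map(X,U_n)$ and the space of such maps into $X$ are both pullbacks of their components.
In a filtered colimit, finite diagrams come from some stage and mapping spaces are filtered colimits, so all the universal properties are inherited.

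(b) The slice has the univalent maps $A\times p_n$.
For $a:1\to FA$, the composite $F_a:\cE/A\to\cE'/FA\xrightarrow{a^*}\cE'$ is a logical extension of $F$ taking the diagonal $\delta$ of $A$ to $a$.
Every object $X\to A$ is naturally the pullback of $A\times X\to A\times A$ along $\delta$.
So every logical extension $H$ is equivalent to $F_{H\delta}$, naturally in $H$.

(c) Applying the hypothesis to the object of paths between two global elements shows that these maps are bijective.
By exponentials, $F$ is then fully faithful on homotopy categories.
Applying the hypothesis to each $U_n$ shows that $F$ is essentially surjective.
Now use \ref{L2}.
\end{proof}

\begin{lem}\label{lem:initial}
In an $\infty$-category with finite limits, an object $X$ is initial if every map into $X$ has a section.
\end{lem}
\begin{proof}
For $k\ge-1$, a map $S^k\to\Map(X,Y)$ is a map $X\to Y^{S^k}$.
A section of $X\times_{Y^{S^k}}Y\to X$ factors it through a point.
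\end{proof}

\begin{rmk}
No Grothendieck universe is hidden in our use of large categories.
Presheaf $\infty$-categories stand for the model categories presenting them.
Theorem~\ref{thm:main} can be read, with the same proof, for models and $\infty$-categories of size at most any fixed infinite cardinal.
\end{rmk}

\section{Strict global sections}
\label{sec:global}

As in \citet{Boc}, we obtain higher global sections by freely adding fillers in contractible types.

\begin{thm}\label{thm:global}
Every small type-theoretic fibration category $\sC$ has a strong fibration functor $\Gamma$ to Kan complexes which presents $\Map_{L\sC}(1,\gamma-)$.
\end{thm}
\begin{proof}
Let $\mathcal A$ be the category of functors $\sC\to\mathrm{Set}$ that preserve the terminal object and pullbacks of fibrations.
It is locally finitely presentable, with filtered colimits computed pointwise.
It contains the functors $h^B=\sC(B,-)$, and $h$ takes pullbacks of fibrations to pushouts in $\mathcal A$.
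Call an object of $\mathcal A$ \emph{trivial} if it is a filtered colimit of functors $h^{B_i}$ with each $B_i$ contractible.
Trivial objects are closed under filtered colimits.
They are also closed under pushout along $h^B\to h^A$ for an acyclic fibration $A\fib B$.
Indeed, the attaching map factors through some stage, and the pushout is then the filtered colimit of the $h^{B_i\times_BA}$.

Now run the small object argument in simplicial objects of $\mathcal A$, starting from the constant object $h^1$.
As generating maps, take the pushout-products of the inclusions $\partial\Delta^m\to\Delta^m$ with these maps $h^B\to h^A$.
In each degree, such a map is a pushout of a coproduct of copies of $h^B\to h^A$.
We obtain a functor $\Gamma:\sC\to\mathrm{sSet}$ which preserves the terminal object and pullbacks of fibrations, takes acyclic fibrations to acyclic Kan fibrations, and is trivial in each degree.
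By Ken Brown's lemma it preserves equivalences.
It preserves acyclic cofibrations because these are equivalences and split monomorphisms.

We show by induction on $m$ that $\Gamma A\to\Gamma B$ lifts against $\Lambda^m_k\to\Delta^m$ for every fibration $A\fib B$.
Let $a:\Lambda^m_k\to\Gamma A$ lie over the restriction of $b\in\Gamma_mB$.
Since $\Gamma_m$ is trivial, $b$ comes from a contractible object over $B$.
After pulling back, we may thus assume that $B$ is contractible.
Similarly, the $k$th vertex of $a$ comes from a contractible object $A'$ over $A$, and by factorization we may assume that $A'\fib A$ is a fibration.
The horn is built from its $k$th vertex by filling horns of dimension less than $m$.
So $a$ lifts to $\Gamma A'$ by the inductive hypothesis.
But $A'\fib B$ is acyclic, so the lifted horn has a filler over $b$, which we project to $\Gamma A$.

Finally, regard $\Gamma$ as the colimit over $\Delta^{\mathrm{op}}$ of the $\Gamma_m$, in functors from $\sC$ to spaces.
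Left Kan extension $\gamma_!$ takes $h^B$ to $\Map(B,-)$, so it inverts each $h^1\to\Gamma_m$, and hence $h^1\to\Gamma$.
As $\Gamma$ preserves equivalences, $\Gamma\simeq\gamma^*\gamma_!\Gamma\simeq\Map(1,\gamma-)$.
\end{proof}

For a small $\infty$-category $\cE$, let $\sM$ be the category of simplicial presheaves on the simplicial category $\mathfrak C\cE$, with the injective model structure.
It presents the presheaf $\infty$-topos $\cP(\cE)$.
It is simplicial and right proper, its cofibrations are the monomorphisms, and its underlying category is a presheaf topos.
The cobar construction is a limit-preserving endofunctor $R$ of $\sM$ which takes objectwise Kan fibrations to injective fibrations and has a natural weak equivalence $X\to RX$ \citep[\S8]{S19}.

\begin{cor}\label{cor:G}
Let $N$ be a model and $P:\cE\to LN$ a functor.
There is a strong fibration functor $G:N\to\sM\f$ presenting $A\mapsto\Map(P-,A)$.
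Moreover, the maps $G(\Theta.A)\to G\Theta$ can be exhibited as pullbacks of a single fibration $\widetilde{\mathbf U}\fib\mathbf U$, compatibly with substitution.
\end{cor}
\begin{proof}
Since $\Gamma$ preserves finite products, the Kan complexes $\Gamma(A^B)$ are the hom-objects of a simplicial category $N_\Delta$.
The map $h^1\to\Gamma$ gives a functor $N\to N_\Delta$.
By function extensionality it inverts homotopy equivalences, so it factors through $LN$.
The induced map $\Map(B,-)\to\Gamma((-)^B)\simeq\Map(B,-)$ preserves the identity of $B$, so it is an equivalence by the Yoneda lemma.
Thus $LN\simeq N_\Delta$, and $P$ is represented by a simplicial functor $\mathfrak C\cE\to N_\Delta$.

Put $G'A=\Gamma(A^{P-})$ and $G=RG'$.
Exponentiation preserves fibrations, limits and equivalences.
Hence $G$ is a strong fibration functor, acyclic cofibrations being handled as above.

The fibrations $U_n.\El\fib U_n$ form a sequence of pullback squares.
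The colimit of their images under $G'$ is an objectwise Kan fibration, of which each of these images is a pullback.
Applying $R$ to it gives $\widetilde{\mathbf U}\fib\mathbf U$.
A type $A$ of level $n$ is classified by $G\Theta\to GU_n\to\mathbf U$, and this does not depend on $n$.
\end{proof}

\section{Universes without large cardinals}
\label{sec:host}

In ZFC, a presheaf topos need not have universes closed under the type formers and containing a given object.
We therefore embed any prescribed small part of it in a category that does.

\begin{prop}\label{prop:host}
Let $\lambda>\omega$ be a limit ordinal, let $D\in V_\lambda$ be a category, and let $\sK$ be the topos of those presheaves on $D$ that belong to $V_\lambda$.
There is a small locally cartesian closed category with families $\sS$ with the following properties.
\begin{enumerate}
\item $\sS$ models extensional type theory with dependent sums and products, finite sums and W-types, and with a cumulative hierarchy of universes $\cU_0\subseteq\cU_1\subseteq\cdots$ closed under them.
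All these operations are uniform.
\item There is a fully faithful functor $\sK\to\sS$ preserving finite limits, dependent products, the initial object, and the pushouts that express binary unions of subobjects.
\item The image of each map of $\sK$ is isomorphic to the projection of a type of level $0$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $D$ is trivial.
We use a partial combinatory algebra in the style of set recursion \citep{Nor}.
Its elements are finite terms: constants $\bar x$ for $x\in V_\lambda$, and the combinators $\mathsf k,\mathsf s,\mathsf{case},\mathsf{ev},\mathsf{tab}$ applied formally to fewer elements than their arities.
Application is the least relation closed under formal partial application, the usual rules for $\mathsf k$ and $\mathsf s$, and the following rules.
\begin{itemize}
\item $\mathsf{case}\,\bar x$ is the combinator for ``true'' if $x$ is empty, and for ``false'' otherwise.
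\item $\mathsf{ev}\,\bar f\,\bar x$ is $\overline{f(x)}$, if $f$ is a function defined at $x$.
\item $\mathsf{tab}\,\bar S\,e$ is $\bar f$, if $f\in V_\lambda$ is a function with domain $S$ and $e\,\bar x$ is $\overline{f(x)}$ for all $x\in S$.
\end{itemize}
By induction on derivations, application is single-valued.

Let $\sS$ be the category of partial equivalence relations (PERs) on this algebra.
Send $S\in V_\lambda$ to the PER in which $x\in S$ has the single realizer $\bar x$.
Using $\mathsf{ev}$, every function between such sets is tracked, so the functor is fully faithful and preserves finite limits.
Using $\mathsf{case}$, it preserves finite coproducts.
The comparison map for dependent products is tracked using $\mathsf{ev}$, and its inverse using $\mathsf{tab}$.

The universes are given by the inductive construction of \citet{Bee} and \citet{All}, which applies to any partial combinatory algebra.
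Thus $\cU_n$ is the least PER of codes, with a decoding to PERs, that contains basic codes for the sets $S\in V_\lambda$ and for the $\cU_m$ with $m<n$, and is closed under codes for $\Sigma$, $\Pi$, equality, $+$ and W.
Two codes are equal when they have the same head and equal arguments, families being compared pointwise.
Types of level $n$ are tracked maps into $\cU_n$, and the type formers act on codes without reference to $n$.
This gives (1).
For a function in $V_\lambda$, the map sending a point to the basic code of its fiber is tracked using $\mathsf{ev}$, which gives (3).

For general $D$, take presheaves on $D$ internal to the model just built.
The presheaf model, with the universes of \citet{HS} and the W-types of hereditarily natural trees of \citet{MP}, is defined within extensional type theory.
The value of each type former at $d\in D$ is given by a formula in the restrictions of its arguments to $D/d$, so it is uniform.
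Natural transformations, finite limits and dependent products of presheaves are built from finite limits and dependent products in the base, so they are preserved.
The initial object and binary unions are built objectwise from finite coproducts, so they are preserved too.
Finally, (3) follows objectwise.
\end{proof}

Indexed W-types are definable from W-types in extensional type theory \citep{GH}, so $\sS$ has them as well.

\section{Tame types}
\label{sec:tame}

Apply Proposition~\ref{prop:host} to the topos $\sM$ of \S\ref{sec:global}, for some large $\lambda$, and identify $\sK\subseteq\sM$ with its image in $\sS$.
By a \textbf{classical fibration} we mean a fibration of $\sM$ lying in $\sK$.
Let $\I=\Delta^1$, and let $\Omega$ be the subobject classifier of $\sK$.
We identify $\varphi:\Omega$ with the corresponding subterminal type.

By Proposition~\ref{prop:host}(2), the following facts remain true in $\sS$.
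The interval $\I$ has connections and distinct endpoints, and the conditions $i\equiv0$ and $i\equiv1$ belong to $\Omega$.
Logically equivalent elements of $\Omega$ are equal, $\Omega$ is closed under disjunction and dependent conjunction, and compatible partial elements can be joined.

Recall that an \emph{extension structure} on a type $X$ is an element of
\[ \Ext(X)\;\equiv\;\sprod{\varphi:\Omega}\sprod{u:\varphi\to X}\{x:X\mid\varphi\Rightarrow x\equiv u\}. \]
A \emph{composition structure} on a family transports elements along paths $\I\to\Theta$ in the base, in either direction, agreeing with any given partial lift of the path.
We use the following results, whose proofs are constructions in extensional type theory from the facts just listed \citep[\S\S4--6]{OP}.
\begin{itemize}
\item Types with composition structure are closed under $1$, $\Sigma$, $\Pi$, path types and retracts, and open boxes in them can be filled.
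\item They have identity types with judgmental computation rule, equivalent to the path types, and they satisfy function extensionality.
\item A type with an extension structure has a composition structure and is contractible, and conversely.
\item The type $X^+\equiv\ssum{\varphi:\Omega}(\varphi\to X)$ has an extension structure, given by dependent conjunction.
\end{itemize}

For each classical fibration $Y\fib Z$, fix a type $Y(z)$ of level $0$ representing it, and a composition structure on this type.
One exists because the generic composition problem is a lifting problem in $\sM$ against the pushout-product of a monomorphism with an endpoint of $\Delta^1$.

\begin{defn}
A \textbf{tame type} over $\Theta\in\sS$ consists of a type $X$ over $\Theta$ (its \emph{carrier}), a composition structure on $X$, a classical fibration $Y\fib Z$, a map $g:\Theta\to Z$, and an equivalence $X\simeq Y(g)$.
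Its terms and its level are those of its carrier.
\end{defn}

\begin{lem}\label{lem:tame}
Tame types form a category with families $\sT$, with uniform unit, $\Sigma$-, $\Pi$- and identity types preserving levels, and with function extensionality.
Let $\sT\f$ be the category of contexts built from $1$ by tame types.
Then $\sK\f\to\sT\f$ is a strong fibration functor, and $L\sT\f\simeq L\sK\f$ is a full subcategory of $\cP(\cE)$.
\end{lem}
\begin{proof}
Carriers and composition structures are supplied by the results above.
For the remaining data we use local universes \citep{LW}.
Suppose $A\simeq Y(g)$ over $\Theta$ and $B\simeq Y'(g')$ over $\Theta.A$.
Composing $g'$ with the inverse equivalence $Y(g)\to A$ gives a map from $\Theta$ to the object $\ssum{z:Z}(Y(z)\to Z')$ of $\sK$.
Over this object, the generic sum and product are classical fibrations.
Their pullbacks are uniformly equivalent to $\sum_AB$ and $\prod_AB$, since sums and products respect equivalences.
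For identity types we use the fiberwise path object of $Y\fib Z$.

The functor $\sK\f\to\sT\f$ is fully faithful and preserves fibrations, their pullbacks, and the terminal object.
An acyclic cofibration $A\to B$ in $\sK\f$ is a strong deformation retract classified by a map $B\to\Omega$.
A section over $A$ of a tame type over $B$ therefore extends, by composing along the deformation with the constant partial lift over $A$.
So acyclic cofibrations are preserved.

In $\sM\f$, $\sK\f$ and $\sT\f$, homotopy is defined by the same interval.
A closed tame type is equivalent to a fiber of a classical fibration over a point $1\to Z$, and this point lies in $\sK$ by fullness.
Now \ref{L2} gives the last statement.
\end{proof}

The purpose of tameness is that it turns choices which are unique up to homotopy into uniform ones.

\begin{lem}\label{lem:support}
Each tame type $K$ over $\Theta$ has a uniformly defined \textbf{support} $[K]:\Theta\to\Omega$, which is itself a tame type of level $0$, with the following properties.
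\begin{enumerate}[label=(\alph*)]
\item $[K]$ is the least $\varphi:\Theta\to\Omega$ implied by $K$.
Logically equivalent tame types have equal supports, as tame types.
\item If $K$ is a proposition, there is a uniform map $[K]\to K$.
In particular, each contractible $K$ has a uniformly chosen term $\iota(K)$.
\end{enumerate}
The map in (b) does not depend on a witness that $K$ is a proposition.
\end{lem}
\begin{proof}
Consider the monomorphisms of $\sM$ that are objectwise inclusions of connected components.
They are fibrations.
They are stable under pullback and can be detected over representables, so they are classified by a subobject $\Omega'\subseteq\Omega$, and $\top:1\to\Omega'$ is one of them.
The image of a classical fibration $Y\fib Z$ is such a monomorphism, with classifying map $\chi:Z\to\Omega'$.

For $K\simeq Y(g)$, put $[K]\equiv\chi g$, with the tame structure pulled back from $\top:1\to\Omega'$.
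The statement that $Y(z)\to\varphi$ implies $\chi(z)\to\varphi$, for all $z$ and $\varphi$, holds in $\sK$ and hence in $\sS$.
This proves (a).

For (b), let $Z^\circ\subseteq Z$ be the intersection of the images of $Y$ and of $\mathsf{isProp}(Y)$.
The fibration $Y$ becomes acyclic after pullback along the epimorphism $Y\times_Z\mathsf{isProp}(Y)\to Z^\circ$.
So its objectwise fibers over $Z^\circ$ are contractible, and it is acyclic over $Z^\circ$.
Fix a section over $Z^\circ$, once for each classical fibration.
If $K$ is a proposition, then the restriction of $g$ to $[K]$ factors uniquely through $Z^\circ$.
Apply the fixed section, and then the equivalence $Y(g)\to K$.
\end{proof}

Now let $\bVt\fib\bV$ be a classical fibration between fibrant objects which is univalent in $\cP(\cE)$.
We assume no closure properties of it.
For a map $p:X\to\bVt(v)$, write $\hfib_p(y)\equiv\ssum{x:X}\Path(px,y)$.
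Define
\begin{align*}
\Rep_n(v)&\equiv\ssum{X:\cU_n}\ssum{p:X\to\bVt(v)}\sprod{y}\Ext(\hfib_p(y)),\\
\cV_n&\equiv\ssum{v:\bV}\Rep_n(v)^+.
\end{align*}
An element of $\cV_n$ is a triple $(v,\varphi,r)$, where $r\equiv(X,p,e)$ is defined when $\varphi$ holds.
We decode it as
\[ \El(v,\varphi,r)\;\equiv\;\ssum{y:\bVt(v)}\big(\varphi\to\{x:X\mid px\equiv y\}\big). \]
This is a Glue type in the sense of \citet{CCHM}, without the strictification step.
We write $\mathsf z(v)$ for the triple with $\varphi\equiv\bot$, so that $\El(\mathsf zv)\cong\bVt(v)$.

\begin{prop}\label{prop:codes}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\cV_n$ is a closed tame type of level $n+1$, and $\mathsf z:\bV\to\cV_n$ is an equivalence.
\item $\El$ is a univalent family of tame types of level $n$, compatible with the inclusions $\cV_n\subseteq\cV_{n+1}$.
\item If a tame type $K$ of level $n$ is equivalent to a pullback of $\bVt$, then it has a uniform \textbf{code} $\ulcorner K\urcorner:\cV_n$, with a uniform isomorphism of carriers $\El\ulcorner K\urcorner\cong K$.
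\end{enumerate}
\end{prop}
\begin{proof}
Part (a) holds because the fibers $\Rep_n(v)^+$ have extension structures.

For (b), let $q:\El(v,\varphi,r)\to\bVt(v)$ be the projection.
We give $\hfib_q(y_0)$ an extension structure.
Suppose given, on $\psi$, an element consisting of $y$, a path $\pi:\Path(y,y_0)$, and $x:\varphi\to X$ over $y$.
On $\varphi$, use $e$ to extend $(x,\pi)$ to an element $(x',\pi')$ of $\hfib_p(y_0)$.
Then $(px',\pi')$ on $\varphi$ and $(y,\pi)$ on $\psi$ are compatible partial elements of the contractible type $\ssum{y}\Path(y,y_0)$.
Extend their join to $(y'',\pi'')$.
Together with $x'$, this is the required extension.

It follows that $\El(v,\varphi,r)$ has a composition structure, being a retract of $\ssum{y}\hfib_q(y)$, and that $q$ is an equivalence.
So $\El$ is tame, and none of this depends on $n$.
By (a) it is equivalent to the family $\bVt$, which is univalent in $\sT$ by Lemma~\ref{lem:tame} and \ref{L3}.

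For (c), the tame type $\ssum{v:\bV}(K\simeq\bVt(v))$ is inhabited, hence contractible by univalence.
From $\iota$ we obtain $v$ and an equivalence $p:K\to\bVt(v)$.
Its fibers are contractible, so they have extension structures $e$.
Take $\ulcorner K\urcorner\equiv(v,\top,(K,p,e))$.
\end{proof}

\section{The glued model}
\label{sec:gluing}

This section is devoted to the following theorem.

\begin{thm}\label{thm:lift0}
Let $N$ be a model of $\T_0$ and $P:\cE\to LN$ a logical functor.
There are a model $M$, a morphism $M\to N$, and an equivalence $LM\simeq\cE$ in $\ElTop$ over $LN$.
\end{thm}

Let $G$ be as in Corollary~\ref{cor:G}, and let $\cP(\cE)\downarrow LG$ be the $\infty$-category of triples $(X_0\in LN,\ X_1\in\cP(\cE),\ X_1\to GX_0)$.
The \emph{matching map} of $X\to\Theta$ is $X_1\to\Theta_1\times_{G\Theta_0}GX_0$.
With $\mathsf y$ the Yoneda embedding, define
\[ j:\cE\to\cP(\cE)\downarrow LG,\qquad j(e)=(Pe,\ \mathsf ye,\ \mathsf ye\to GPe). \]
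Any set of maps in an $\infty$-topos consists of pullbacks of a single univalent map \citep[\S6.1.6]{HTT}.
Choose $\bVt\fib\bV$ in this way for the matching maps of all the $j(p_n)$.
Then choose $\lambda$ so large that $\sK$ contains this fibration, $\widetilde{\mathbf U}\fib\mathbf U$, the values of $G$, and fibrant replacements of the representables.

By Corollary~\ref{cor:G}, each type $A$ over $\Theta$ in $N$ yields, uniformly, a tame type $GA$ of level $0$ over $G\Theta$ with $G\Theta.GA\cong G(\Theta.A)$.
So we can form the split gluing model $\sG$ \citep{S15,KHS}.
A context is a triple $\Theta=(\Theta_0\in N,\ \Theta_1\in\sS,\ \Theta_1\to G\Theta_0)$.
A type $A$ over it consists of a type $A_0$ over $\Theta_0$ and a tame type $A_1$ over $\Theta_1.GA_0$, its \emph{vertical part}.
We define two tame types over $\Theta_1$:
\[ \Tot A\equiv\ssum{x:GA_0}A_1(x),\qquad A\langle a_0\rangle\equiv A_1(Ga_0), \]
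where $a_0$ is a term of $A_0$.
We call the second one the \emph{vertical fiber} over $a_0$.
A term of $A$ is a term $a_0$ together with a term of $A\langle a_0\rangle$.

The unit type has trivial vertical part.
The vertical parts of dependent sums, dependent products and identity types are
\begin{align*}
(x,y)&\mapsto\ssum{x_1:A_1(x)}B_1(x,x_1,y),\\
f&\mapsto\sprod{x:GA_0}\sprod{x_1:A_1(x)}B_1(x,x_1,f\cdot x),\\
\xi&\mapsto\ssum{w:\Tot A}(\rho(w)=\xi).
\end{align*}
Here $f\cdot x$ is the image under $G$ of application.
The variable $\xi$ ranges over the tuples $(x,x_1,y,y_1,q)$ with $q:G(\mathsf{Id}_{A_0})(x,y)$, and $\rho(x,x_1)\equiv(x,x_1,x,x_1,G\refl(x))$.
The vertical part of the identity eliminator is path induction in $\sT$ on $\rho(w)=\xi$, so it computes.
All these operations are uniform, and the projection $\sG\to N$ preserves them strictly.

Let $\sG\f$ be the category of contexts built from $1$ by types.
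It is equivalent to the category of Reedy fibrant objects of $\sT\f\downarrow G$.
By \citet[\S12]{S15}, it satisfies function extensionality and its equivalences are the componentwise ones.

\begin{lem}\label{lem:vertical}
Let $A$ be a type over a context of $\sG\f$, and $a_0$ a term of $A_0$.
\begin{enumerate}[label=(\alph*)]
\item If $A$ is contractible, or a proposition, then so is $A\langle a_0\rangle$.
\item For $x,y:A\langle a_0\rangle$ there is a uniform equivalence $\Path(x,y)\simeq(x=y)\langle\refl\rangle$, with a uniform path from the image of the constant path to reflexivity.
\end{enumerate}
\end{lem}
\begin{proof}
If $A$ is contractible, then so are $GA_0$ and $\Tot A$, hence so are the fibers $A_1(x)$.
Applying this to $\ssum{y:A}(x=y)$ shows that $\ssum{y:A\langle a_0\rangle}(x=y)\langle\refl\rangle$ is contractible, and $\iota$ provides a uniform witness.
So transport of reflexivity gives (b).
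The case of propositions follows from (b) and the contractible case.
\end{proof}

\begin{lem}\label{lem:j}
$L\sG\f$ is the full subcategory $L\sT\f\downarrow LG$ of $\cP(\cE)\downarrow LG$.
The functor $j:\cE\to L\sG\f$ is fully faithful and preserves finite limits and dependent products.
\end{lem}
\begin{proof}
The functor $L\sG\f\to L\sT\f\downarrow LG$ is left exact and conservative.
Given a map $X\to\Theta$ with $\Theta\in\sG\f$, represent $X_0\to\Theta_0$ by a type of $N$, and then the matching map by a tame type.
So the functor is an equivalence by \ref{L2}.

By the Yoneda lemma and the definition of $G$,
\[ \Map(je,X)\;\simeq\;\Map(Pe,X_0)\times_{GX_0(e)}X_1(e)\;\simeq\;X_1(e). \]
Thus $j$ is fully faithful.
It preserves finite limits because $P$ and $\mathsf y$ do.
Consider the comparison map $j(\Pi_fg)\to\Pi_{jf}(jg)$.
Its $0$-component is an equivalence, as $P$ and the projection to $LN$ preserve dependent products.
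It is inverted by each $\Map(je,-)$, as $j$ is fully faithful and preserves pullbacks.
So its $1$-component is an equivalence too.
\end{proof}

Call a type of $\sG\f$ \textbf{$n$-good} if its projection is a homotopy pullback of $j(p_n)$.
Following Shulman's formula for the glued universe, let $\mathfrak U_n$ be the closed type lying over $U_n$ whose vertical part is
\[ A\;\mapsto\;(G\El(A)\to\cV_n). \]
It carries a family of types, whose vertical part at $(A,R)$ is $x\mapsto\El(Rx)$.

\begin{lem}\label{lem:good}
There is a support $\good_n$ on $\Tot\,\mathfrak U_n$ such that the subtype $\mathfrak V_n\subseteq\mathfrak U_n$ which it defines has the following properties.
A term of $\mathfrak U_n$ over a context of $\sG\f$ lies in $\mathfrak V_n$ exactly when the type it names is $n$-good.
The family over $\mathfrak V_n$ is equivalent to $j(p_n)$.
\end{lem}
\begin{proof}
In $L\sG\f$, an object over $\Theta$ is an object $X_0$ over $\Theta_0$ together with an object over $\Theta_1\times_{G\Theta_0}GX_0$.
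A map $\Theta\to\mathfrak U_n$ is a map $\Theta_0\to U_n$, naming some $X_0$, together with a map $\Theta_1\times_{G\Theta_0}GX_0\to\cV_n$.
Since $U_n$ and $\cV_n$ are univalent, it follows that $\mathfrak U_n$ is univalent.

The map $j(p_n)$ is also univalent, because univalence can be expressed by finite limits and dependent products.
By the choice of $\bV$, it is classified by a map $jU_n\to\mathfrak U_n$, which is therefore a monomorphism of $L\sG\f$.
Its $0$-component is an equivalence, since $P$ is logical.
So it is represented by a tame proposition over $\Tot\,\mathfrak U_n$.
Let $\good_n$ be the support of this proposition; the two are equivalent by Lemma~\ref{lem:support}.
By univalence, a term names an $n$-good type exactly when it factors through $jU_n$ up to homotopy.
Since $\mathfrak V_n\to\mathfrak U_n$ is a fibration, it then factors through $\mathfrak V_n$ strictly.
\end{proof}

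\begin{proof}[Proof of Theorem~\ref{thm:lift0}]
Define a type of level $n$ over $\Theta$ to be a term of $\mathfrak V_n$.
This is a type $A_0$ of level $n$ in $N$ and a map $R:\Theta_1.GA_0\to\cV_n$, such that the \emph{underlying type} $(A_0,\El R)$ of $\sG$ is $n$-good.
These sets increase with $n$, and the underlying type does not depend on $n$.
The contexts of $M$ are finite lists of such types.
Its terms and substitutions are those of the underlying types and contexts in $\sG$.
By induction and Lemma~\ref{lem:j}, every context of $M$ lies in the essential image of $j$.

Let $K$ be an $n$-good type of $\sG$ with both components of level $n$.
Then $K_1$ is equivalent to a pullback of $\bVt$.
By Proposition~\ref{prop:codes}, $(K_0,\ulcorner K_1\urcorner)$ is a uniformly defined type of level $n$ in $M$, whose projection is isomorphic to that of $K$ over the identity in $N$.

Apply this to the unit type, sums, products and identity types formed in $\sG$ from underlying types of level $n$.
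These are $n$-good by Lemma~\ref{lem:j} and the closure properties of $n$-small maps in $\cE$.
Transferring the term formers along the isomorphisms gives $M$ these type formers, strictly over those of $N$.
Likewise $\mathfrak V_n\simeq jU_n$ is $(n+1)$-good and has components of level $n+1$.
We take its code as the $n$th universe of $M$.

The functor $M\to\sG\f$ is fully faithful and preserves fibrations, their pullbacks, path objects and dependent products.
By \ref{L2}, $LM\to L\sG\f$ is fully faithful.
Its essential image is that of $j$, since every object of $\cE$ is a fiber of some $p_n$.
We obtain an equivalence $LM\simeq\cE$ over $LN$ which matches the universes.
In particular, function extensionality and univalence are inhabited in $M$.
They are propositions, so by Lemma~\ref{lem:vertical}(a) we can choose witnesses lying over those of $N$.
\end{proof}

\begin{cor}\label{cor:init0}
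$L\Syn_0$ is initial in $\ElTop$.
\end{cor}
\begin{proof}
Any logical functor into $L\Syn_0$ is presented by a morphism $M\to\Syn_0$, and this has a section because $\Syn_0$ is initial.
Apply Lemmas~\ref{lem:eltop}(a) and~\ref{lem:initial}.
\end{proof}

Thus every closed type of $\T_0$ has an interpretation in every elementary $\infty$-topos $\cE$, preserved by logical functors.
A \emph{sentence} is a closed type that $\T_0$ proves to be a proposition.
We say that $\cE$ \textbf{validates} it if its interpretation is terminal.
When $\cE\simeq LM$, this just means that it is inhabited in $M$.

\section{Higher inductive types}
\label{sec:hits}

Our argument needs to know the shape of the point constructors of a higher inductive type, but almost nothing about its other constructors.

\begin{defn}
An \textbf{inductive scheme} consists of the following expressions, written using only $1$, $\Sigma$, $\Pi$ and identity types.
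\begin{enumerate}
\item A finite list of \emph{parameters}, each a family of types or a term.
\item For a type $T$, finitely many types of \emph{point constructors}
\[ c:\sprod{a:A}(B^1(a)\to T)\to\cdots\to(B^k(a)\to T)\to T\qquad(k\ge0), \]
where $A$ and the $B^l$ depend only on the parameters, and a type $H(T,c)$ of \emph{higher constructors}.
We call $(T,c,h)$, with $h:H(T,c)$, an \emph{algebra}.
\item For an algebra, a family $C$ over $T$, and for each point constructor a method
\[ d:\sprod{a,f^1,\dots,f^k}\big(\sprod{b}C(f^1b)\big)\to\cdots\to\big(\sprod{b}C(f^kb)\big)\to C(c(a,f)), \]
a type $H'$ of \emph{higher methods}.
We call $(C,d,h')$, with $h':H'$, a \emph{motive}.
\item For a motive, a function $t:\sprod{x}C(x)$, and for each point constructor a term
\[ \beta:\sprod{a,f}\big(t(c(a,f))=d(a,f,t\circ f)\big), \]
a type $H''$ of \emph{higher computation rules}.
We call $(t,\beta,h'')$, with $h'':H''$, a \emph{section} of the motive.
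\end{enumerate}
Let $\Alg_n$ be the type of algebras with $T:U_n$.
Let $\Ind_m(x)$ be the proposition that every $U_m$-valued motive over the algebra $x$ has a contractible type of sections.
The scheme is \textbf{regular} if $\T_0$ proves the following, for parameters of level $n$ and all $m\ge n$.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If every $U_m$-valued motive over $x:\Alg_n$ has a section, then $\Ind_m(x)$.
\item\label{R2} The type $\ssum{x:\Alg_n}\Ind_n(x)$ is a proposition.
\end{enumerate}
\end{defn}

For a regular scheme and $m\ge n$, the statement that $\ssum{x:\Alg_n}\Ind_m(x)$ holds for all parameters of level $n$ is a sentence.
We call these the \emph{existence sentences} of the scheme.

\begin{defn}
A \textbf{theory} $\T$ consists of a set of regular schemes and a set of sentences, its \emph{axioms}.
A \textbf{model of $\T$} is a model of $\T_0$ with a witness for each axiom and, for each scheme, uniform operations which assign:
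\begin{enumerate}
\item to all parameters an algebra, of level $n$ whenever they are;
\item to every motive over it, of any level, a section in which $t(c(a,f))\equiv d(a,f,t\circ f)$ and $\beta$ is reflexivity.
\end{enumerate}
These form a category $\Mod_\T$, with an initial object $\Syn_\T$.
Let $\ElTop_\T$ be the full subcategory of $\ElTop$ whose objects validate the axioms and all the existence sentences.
\end{defn}

By \ref{R1}, $L$ takes $\Mod_\T$ into $\ElTop_\T$.
This subcategory is closed under finite limits, and it contains the codomain of any logical functor whose domain it contains.

\begin{egs}\label{egs:schemes}
The empty type, binary sums, natural numbers, W-types, pushouts and propositional truncations are given by schemes.
For each of them, having sections of all motives, having contractible types of sections, and being homotopy-initial are equivalent, and homotopy-initial algebras form a proposition \citep{AGS,Soj,Book}.
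So they are regular.

For these schemes, $\cE$ validates the existence sentences exactly when the corresponding initial algebras exist in all its slices and are $n$-small for $n$-small parameters.
Indeed, the type of homomorphisms represents the space of homomorphisms in each slice, and initial algebras are stable under pullback because dependent product gives a right adjoint to pullback of algebras.
So the empty type and pushouts correspond to finite colimits under which the $n$-small objects of each slice are closed, and the natural numbers to a $0$-small natural numbers object.
Propositional resizing is a set of axioms, valid exactly when all monomorphisms are $0$-small.
\end{egs}

\begin{thm}\label{thm:lift}
In Theorem~\ref{thm:lift0}, suppose that $N$ is a model of $\T$ and $\cE\in\ElTop_\T$.
Then $M\to N$ can be made a morphism of models of $\T$.
\end{thm}

The axioms are handled just as univalence was.
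So fix a scheme, and parameters of level $n$ over a context $\Theta$ of $M$.
Let $a_0=(T_0,c_0,h_0)$ be the algebra that $N$ assigns to their $0$-components.
Call an algebra \emph{inductive} if it satisfies $\Ind_m$ for all $m\ge n$.
We first choose an inductive algebra uniformly, and then modify it so that it computes.

\begin{lem}\label{lem:weakalg}
There is a uniform choice of an inductive algebra $(T,c,h)$ of level $n$ in $M$, lying over $a_0$, such that $T$ is given by $\mathsf z\circ v$ for some $v:GT_0\to\bV$.
\end{lem}
\begin{proof}
The existence sentences hold in $M$.
By \ref{R2}, the type $\ssum{x:\Alg_n}\Ind_n(x)$ is therefore contractible, and its algebra is inductive.
By \ref{R1}, $a_0$ extends to a term of the $0$-component of this type.
Now apply Lemma~\ref{lem:vertical}(a) to this type and to $\Ind_n$.
We find that the inductive algebras over $a_0$ form a single homotopy class of terms $x$ of $\Alg_n\langle a_0\rangle$, and that $\Path(x,y)$ is a proposition for such an $x$ and a variable $y$.

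Restricting the carrier to have the form $\mathsf z\circ v$ turns $\Alg_n\langle a_0\rangle$ into the equivalent type
\[ F_n\;\equiv\;\ssum{v:GT_0\to\bV}\ssum{\good_n(\mathsf zv)}\mathsf{Str}(v), \]
where $\mathsf{Str}(v)$ is the vertical fiber over $(c_0,h_0)$ of the type of constructors.
So we may take $x\equiv(v_x,s_x)$ in $F_n$.
The type formers of $M$ are uniform, so $\mathsf{Str}$ does not depend on $n$.
Thus $F_n$ is the subtype of $F_{n+1}$ defined by the support $\good_n$, and has the same path types.

By transport and Lemma~\ref{lem:support}(a), $[\Path(v_x,v)]$ implies $\good_n(\mathsf zv)$.
Hence we can form the tame type
\[ K\;\equiv\;\ssum{v:GT_0\to\bV}\ssum{[\Path(v_x,v)]}\ssum{s:\mathsf{Str}(v)}[\Path(x,(v,s))]. \]
It is equivalent to $\ssum{y:F_n}\Path(x,y)$, so it is contractible.
The choices of $x$ and $n$ enter only through the two supports, and these depend only on logical equivalence classes.
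So $K$ is independent of both choices.
Since inductive algebras are stable under substitution, $K$ is uniform.
Take the algebra given by $\iota(K)$.
\end{proof}

Let $J\equiv\Tot\,T\cong\ssum{x:GT_0}\bVt(vx)$.
Let $S$ be the disjoint sum, over the point constructors, of $\Tot$ of their types of arguments $(a,f^1,\dots,f^k)$.
The constructors give a map $c:S\to J$.
Each $s:S$ has a type of \emph{positions} $b$, namely the disjoint sum of the $\Tot\,B^l(a)$, and application gives an element $s_b:J$ at each position.

Define a family $Q$ over $J$ in $\sS$, of level $n$, as the indexed W-type with the single constructor
\[ \node:\Big(\ssum{s:S,\ c(s)\equiv w}\sprod{b}Q(s_b)\Big)^{+}\longrightarrow Q(w). \]
Since $\node$ is an isomorphism, each $Q(w)$ has an extension structure.

\begin{lem}\label{lem:freealg}
There is a uniform inductive algebra $(\widehat T,\hat c,\hat h)$ of level $n$ over $a_0$, with $\Tot\,\widehat T\cong\ssum{w:J}Q(w)$.
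The arguments of its point constructors correspond to pairs $s:S$ and $q:\sprod{b}Q(s_b)$, and
\[ \hat c(s,q)\equiv\big(c(s),\,\node(\top,(s,q))\big). \]
\end{lem}
\begin{proof}
For $x:GT_0$, the type $\ssum{y:\bVt(vx)}Q(x,y)$ has a composition structure, and its projection to $\bVt(vx)$ is an equivalence.
This gives a uniform element $r(x):\Rep_n(vx)$.
For $i:\I$, let $T^i$ be the type over $T_0$ given by
\[ x\mapsto(vx,\ (i\equiv1),\ r(x)). \]
Then $T^0\equiv T$, so $\good_n$ holds for all $i$ by transport.
We have $\Tot\,T^i\cong\ssum{w:J}((i\equiv1)\to Q(w))$.

By the formula for dependent products in $\sG$, the arguments of the point constructors for $T^i$ correspond to pairs $s:S$ and $q:(i\equiv1)\to\sprod{b}Q(s_b)$.
Let $c^i(s,q)$ consist of $c(s)$ and the partial element $\node(\top,(s,q))$.
Then $(T^i,c^i)$ is a path in the vertical fiber over $(T_0,c_0)$, starting at $(T,c)$.
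Transport $h$ along it in the tame family $H\langle h_0\rangle$, and let $(\widehat T,\hat c,\hat h)$ be the result at $i\equiv1$.
By Lemma~\ref{lem:vertical}(b) this algebra is homotopic to $(T,c,h)$, so it is inductive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We assign to the parameters the algebra of Lemma~\ref{lem:freealg}.
Let $(C,d,h')$ be a motive over it, and let $(t_0,\refl,h''_0)$ be the section that $N$ assigns to its $0$-component.
The type of sections is contractible.
So Lemma~\ref{lem:vertical}(a) and $\iota$ give a uniform section $(t,\beta,h'')$ lying over that of $N$.
It suffices to find a uniform path, in the vertical fiber over $(t_0,\refl)$, from $(t,\beta)$ to a pair $(t',\refl)$ in which $t'$ computes strictly.
We can then transport $h''$ along it in the tame family $H''\langle h''_0\rangle$.

For $x:\Tot\,\widehat T$, let $Z(x)$ be the vertical part of $C$ at $x$ and the value of $Gt_0$.
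For a pair $(s,q)$, write $x_b\equiv(s_b,q(b))$.
Because $t_0$ computes strictly, the vertical part of $d$ gives maps
\[ d_{s,q}:\big(\sprod{b}Z(x_b)\big)\to Z(\hat c(s,q)). \]
By Lemma~\ref{lem:vertical}(b), the vertical fiber in question is uniformly equivalent to
\[ D\;\equiv\;\ssum{\tau:\prod_xZ(x)}\sprod{s,q}\Path\big(\tau(\hat c(s,q)),\ d_{s,q}(b\mapsto\tau(x_b))\big), \]
with constant paths corresponding to reflexivity.
So it remains to join each $(\tau,\beta):D$ uniformly to an element whose paths are constant.

The type $Y(x)\equiv\{\varepsilon:\I\to Z(x)\mid\varepsilon(0)\equiv\tau(x)\}$ is contractible, so it has an extension structure.
We define $\varepsilon_x:Y(x)$ by recursion on $Q$.
Let $x\equiv(w,\node(\varphi,u))$.
When $\varphi$ holds, we have $u\equiv(s,q)$ and $x\equiv\hat c(s,q)$, and the $\varepsilon_{x_b}$ are already defined.
In that case, fill the open square $\sigma_{s,q}:\I\times\I\to Z(x)$ with the three sides
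\begin{align*}
\sigma_{s,q}(i,0)&\equiv\beta(s,q)(i),\\
\sigma_{s,q}(1,k)&\equiv d_{s,q}(b\mapsto\varepsilon_{x_b}(k)),\\
\sigma_{s,q}(i,1)&\equiv d_{s,q}(b\mapsto\varepsilon_{x_b}(1)).
\end{align*}
Its fourth side $\sigma_{s,q}(0,-)$ is an element of $Y(x)$ defined on $\varphi$.
Let $\varepsilon_x$ be its extension.

Taking $\varphi\equiv\top$ gives $\varepsilon_{\hat c(s,q)}\equiv\sigma_{s,q}(0,-)$.
Therefore
\[ k\;\mapsto\;\big(x\mapsto\varepsilon_x(k),\ (s,q)\mapsto\sigma_{s,q}(-,k)\big) \]
is a path in $D$.
It starts at $(\tau,\beta)$, and at $k\equiv1$ its second component consists of constant paths.
Every step was uniform, and no $0$-component was changed, so $M\to N$ preserves the new operations strictly.
\end{proof}

The argument of Corollary~\ref{cor:init0} now gives:

\begin{cor}\label{cor:init}
$L\Syn_\T$ is initial in $\ElTop_\T$.\qed
\end{cor}

\section{The internal language theorem}
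\label{sec:equiv}

Let $\mathcal W$ be the class of morphisms of models that $L$ takes to equivalences.
By \ref{L2}, these are the morphisms inducing equivalences of homotopy categories of contexts.

\begin{thm}\label{thm:main}
For every theory $\T$, localization induces an equivalence of $\infty$-categories $\Mod_\T[\mathcal W^{-1}]\simeq\ElTop_\T$.
\end{thm}

The reason that initiality suffices is that every type or term in context can be packaged as a closed term, using universes and dependent products.
So the only cells we need to attach to a model are closed terms.

\begin{proof}
For a closed type $A$ of a model $M$, let $M[A]$ be the model whose contexts are the extensions of $A$.
A morphism $M[A]\to M'$ is a morphism $f:M\to M'$ together with a closed term of $fA$.
Hence $M'[fA]$ is the pushout of $M[A]$ along $f$.
By \ref{L3} we have $L(M[A])\simeq LM/A$, so $L$ preserves this pushout by Lemma~\ref{lem:eltop}(b).
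It also preserves filtered colimits, since a homotopy equivalence in such a colimit is already one at some stage.
Call a transfinite composite of morphisms $M\to M[A]$ a \emph{cofibration}.
Then pushouts of cofibrations exist, are cofibrations, and are preserved by $L$.

We claim that every logical functor $F:LM\to\cE$ factors as $LM\to LM'\simeq\cE$ for some cofibration $M\to M'$.
Start with $M_0=M$ and $F_0=F$.
Given $F_k:LM_k\to\cE$, form $M_{k+1}$ by adjoining a term of $A$ for each closed type $A$ of $M_k$ and each class in $\pi_0\Map(1,F_kA)$.
By Lemma~\ref{lem:eltop}, $F_k$ extends to a logical functor $F_{k+1}$ sending each new term to its class.
Let $M'$ be the colimit.
The induced functor $LM'\to\cE$ is an equivalence by Lemma~\ref{lem:eltop}(c), which proves the claim.

The same construction, with closed terms in place of homotopy classes, factors every morphism of models functorially as a cofibration followed by a map in $\mathcal W$.
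Thus $\Mod_\T$ has the same localization as its full subcategory of models $M$ for which $\Syn_\T\to M$ is a cofibration.
That subcategory is a category of cofibrant objects; acyclic cofibrations are stable under pushout because $L$ preserves these pushouts.

By Corollary~\ref{cor:init}, $L$ preserves the initial object.
By the claim, every span in $\ElTop_\T$ is then equivalent to the image of a span of cofibrations, so $\ElTop_\T$ has finite colimits.
By the dual of \ref{L1}, the functor $\Mod_\T[\mathcal W^{-1}]\to\ElTop_\T$ preserves finite colimits, and it is conservative by the definition of $\mathcal W$.
The claim is the remaining hypothesis in the dual of \ref{L2}.
\end{proof}

\section{Oplax limits over arbitrary categories}
\label{sec:oplax}

Let $x\mapsto\cE_x$, $\alpha\mapsto\alpha^*$ be a functor from $I^{\mathrm{op}}$ to $\infty$-categories.
Its \emph{oplax limit} is the $\infty$-category of sections of the associated cartesian fibration.
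An object consists of objects $X_x\in\cE_x$ and coherent maps $X_x\to\alpha^*X_y$ for $\alpha:x\to y$.
For a constant functor, this is the category of $I$-diagrams.

\begin{thm}\label{thm:oplax}
Let $\kappa$ be an uncountable regular cardinal and $I$ a $\kappa$-small $\infty$-category, or let $\kappa=\omega$ and $I$ be a finite poset.
Suppose that:
\begin{enumerate}
\item each $\cE_x$ is an elementary $\infty$-topos with $\kappa$-small limits, whose $n$-small maps are closed under $\kappa$-small limits in the arrow category;
\item each $\alpha^*$ preserves $\kappa$-small limits and $n$-small maps.
\end{enumerate}
Let $\cO$ be the full subcategory of the oplax limit on the objects that are pointwise $n$-small for some $n$.
Then $\cO$ is presented by a model of $\T_0$, whose $n$th universe classifies the pointwise $n$-small maps.
The model can be taken to have the empty type, binary sums, natural numbers, pushouts, propositional truncations or resizing, if every $\cE_x$ does.
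\end{thm}
\begin{proof}
We work in the whole oplax limit, and call a map $n$-small if it is so pointwise.
There $\kappa$-small limits exist and are pointwise.
Evaluation at $x$ has a right adjoint $R_x$, with $(R_xA)_y=\lim_{\alpha:y\to x}\alpha^*A$, and $R_x$ preserves $n$-small maps.
Mapping spaces are limits over the twisted arrow category \citep{GHN}:
\[ \Map(X,Z)\simeq\lim_{\alpha:x\to y}\Map(X_x,\alpha^*Z_y). \]

Given $Z\to Y\xrightarrow{f}\Theta$, put $D_\alpha=\Pi_{f_x}(Y_x\times_{\alpha^*Y_y}\alpha^*Z_y)$.
For $X$ over $\Theta$, the formula gives
\[ \Map_{/Y}(f^*X,Z)\simeq\lim_{\alpha:x\to y}\Map_{/\Theta_x}(X_x,D_\alpha). \]
As a functor of $X$, each term is represented by $\Theta\times_{R_x\Theta_x}R_xD_\alpha$.
So $\Pi_fZ$ exists, and it is $n$-small over $\Theta$ if both given maps are $n$-small.
Closure under composition and diagonals is pointwise.

Let $\mathcal S_n(X)$ be the space of $n$-small maps into $X$.
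We must show that $\mathcal S_n$ is represented by an $(n+1)$-small object.
For $I=[k]$ we use induction on $k$, the case $k=0$ being given.
The oplax limit over $[k]$ is a comma category $\cE_0\downarrow F$, where $F$ is defined on the oplax limit over $\{1,\dots,k\}$.
Let $\widetilde V\to V$ be the classifier there.
Since $n$-small maps are closed under composition and diagonals, a map is $n$-small exactly when its restriction and its matching map are.
So the classifier over $[k]$ is given by Shulman's formula: it consists of $V$ and the exponential over $FV$ of $FV\times U_n$ by $F\widetilde V$.
This object is $(n+1)$-small.

A general $I$ is a $\kappa$-small colimit of simplices $\sigma:[k]\to I$.
So $\mathcal S_n(X)$ is a $\kappa$-small limit of spaces $\Map(\sigma^*X,V^\sigma)$, where $V^\sigma$ is the classifier over $[k]$.
Each of these is a finite limit of spaces $\Map(X,R_xA)$ with $A$ being $(n+1)$-small.
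Hence $\mathcal S_n$ is representable as required, and $\cO$ is an elementary $\infty$-topos.

For each of the five schemes listed, the algebras in a slice of the oplax limit are the sections of a cartesian fibration, whose fibers are the categories of algebras in the slices of the $\cE_x$.
This uses only that $\alpha^*$ is left exact.
Fiberwise initial objects form an initial section, so initial algebras exist and are pointwise.
Monomorphisms are pointwise as well, so resizing is inherited.
Now apply Examples~\ref{egs:schemes} and Theorem~\ref{thm:main}.
\end{proof}

When $\kappa=\omega$, hypothesis (1) holds in every elementary $\infty$-topos.
So models can be glued along any left exact functor between their localizations that preserves $n$-small maps.

\section{Scones and canonicity}
\label{sec:scones}

We end with Freyd's argument, applied as in \citet[\S13]{S15} but with spaces in place of groupoids.
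Without resizing, homotopy canonicity is due to \citet{KSa} and \citet{Boc}.

\begin{thm}
Assume there are inaccessible cardinals $\kappa_0<\kappa_1<\cdots$.
Let $\T$ consist of the six schemes of Examples~\ref{egs:schemes}, with or without propositional resizing.
Then the following hold in $\Syn_\T$.
\begin{enumerate}
\item Every closed natural number is homotopic to a unique numeral.
\item Every closed term of $A+B$ is homotopic to the image of a closed term of $A$ or of $B$.
\item If $\|A\|$ has a closed term, then so does $A$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\mathcal S$ be the $\infty$-category of spaces that are $\kappa_n$-small for some $n$, a map being $n$-small if its fibers are $\kappa_n$-small.
It belongs to $\ElTop_\T$.
The functor $\Gamma=\Map(1,-):L\Syn_\T\to\mathcal S$ is left exact and takes countable values.
By Theorem~\ref{thm:oplax}, the scone $\mathcal S\downarrow\Gamma$ is an elementary $\infty$-topos validating all of $\T$ except possibly W-types, with those initial algebras computed pointwise.
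The formulas in that proof show that its projection to $L\Syn_\T$ is logical.

For W-types, let $B\to A\to\Theta$ be $n$-small maps of the scone, and let $W_0$ be the W-type of their $0$-components.
On objects with $0$-component $W_0$, the polynomial functor followed by the structure map of $W_0$ induces a polynomial endofunctor of spaces over $\Theta_1\times_{\Gamma\Theta_0}\Gamma W_0$.
Over each point of $\Theta_1$, its shapes and arities are $\kappa_n$-small.
By transfinite iteration it has an initial algebra $W_1$ with $\kappa_n$-small fibers.
For any algebra $X$ in the scone, the space of homomorphisms $g:W_0\to X_0$ is contractible.
The homomorphisms $(W_0,W_1)\to X$ over $g$ are the homomorphisms $W_1\to g^*X_1$, and these form a contractible space too.
So the scone belongs to $\ElTop_\T$.

By Corollary~\ref{cor:init}, the projection has a logical section $s$.
It preserves initial algebras, since it preserves the propositions $\Ind_m$.
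Applying $s$ to a closed term of a type $X$ lifts that term along $(sX)_1\to\Gamma X$.
For the natural numbers, $(sX)_1$ is $\mathbb N$, mapped to the numerals.
For $A+B$, it is $(sA)_1+(sB)_1$.
For $\|A\|$, it is inhabited only if $(sA)_1$ is, and then $\Gamma A$ is inhabited.
Finally, distinct numerals are not homotopic, because there is a logical functor $L\Syn_\T\to\mathcal S$.
\end{proof}

\end{document}
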